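\documentclass[11pt]{article}
\title{The optimal stable range for the odd rational homology of the moduli space of curves with level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\av}{av}
\newcommand\Torelli{\mathcal{I}}
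\newcommand\M{\mathcal{M}}
\newcommand\Mbar{\overline{\mathcal{M}}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Theorems of Gaifullin and Borel imply that a finite-index subgroup of the genus $g$ mapping class group containing the Torelli group has the same $k$th rational homology as the whole group when $g \geq k+2$. We prove that this bound is optimal for every odd $k$. More precisely, for each odd $k$ with $g-1 \leq k \leq 2g-3$, one of the two spin mapping class groups has additional homology in degree $k$. In particular, in every even genus the analogue of Borel's range $k \leq g-1$ for $\Sp_{2g}(\Z)$ is false for the mapping class group. The same classes survive on surfaces with punctures and boundary components.
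\end{abstract}

\section{Introduction}

Write $\Mod_g$ for the mapping class group of the closed oriented surface $\Sigma_g$ of genus $g$, and $\Torelli_g$ for its Torelli subgroup, which consists of the mapping classes acting trivially on $\HH_1(\Sigma_g;\Z)$. If $\Gamma < \Mod_g$ has finite index, then by transfer the map
\begin{equation}\label{eqn:comparison}
\HH_k(\Gamma;\Q) \longrightarrow \HH_k(\Mod_g;\Q)
\end{equation}
is onto. Putman \cite{PutmanH2} proved that it is an isomorphism when $\Torelli_g < \Gamma$, $k=2$ and $g \geq 5$, and he conjectured a similar statement in each degree. This is now known for $g \geq k+2$. Our main theorem shows that in odd degrees this is exactly the right bound.

\begin{theorem}[Optimal stable range in odd degrees]\label{theorem:main}
Let $k \geq 1$ be odd and let $g \geq (k+3)/2$. The following are equivalent.
\begin{enumerate}
\item The map \eqref{eqn:comparison} is an isomorphism for every finite-index $\Gamma < \Mod_g$ containing $\Torelli_g$.
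\item The map \eqref{eqn:comparison} is an isomorphism for both spin mapping class groups.
\item $g \geq k+2$.
\end{enumerate}
\end{theorem}

\noindent
The implication $3 \Rightarrow 1$ follows quickly from work of Gaifullin \cite{Gaifullin} and Borel, and is not ours. What is new is $2 \Rightarrow 3$. It follows from the next theorem, in which $\Mod_g(\omega)$ is the stabilizer of a spin structure $\omega$.

\begin{theorem}[Unstable homology, closed case]\label{theorem:closed}
Let $g \geq 2$ and let $k$ be odd with $g-1 \leq k \leq 2g-3$. If $\omega$ is a spin structure on $\Sigma_g$ with
$$\Arf(\omega) \equiv g - \frac{k-1}{2} \pmod 2,$$
then $\HH_k(\Mod_g(\omega);\Q) \rightarrow \HH_k(\Mod_g;\Q)$ is not injective.
\end{theorem}

\noindent
Theorem \ref{theorem:general} below extends this to surfaces with punctures and boundary.

\paragraph{Examples.}
Here are two instances of Theorem \ref{theorem:closed}.

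\begin{example}[Spin subgroup]
If $g$ is even and $\Arf(\omega) \equiv g/2+1$, then $\Mod_g(\omega)$ has more rational homology than $\Mod_g$ in degree $g-1$. For instance, $\HH_3(\Mod_4(\omega);\Q) \neq 0$ for odd $\omega$, whereas $\HH_3(\Mod_4;\Q)=0$ by \cite{Tommasi}.
\end{example}

\begin{example}[Level $L$ subgroup]
Let $\Mod_g(L)$ be the kernel of $\Mod_g \rightarrow \Sp_{2g}(\Z/L)$. For even $L$ it fixes every spin structure. Hence for $g$ and $L$ even, the first degree in which $\Mod_g(L)$ and $\Mod_g$ have different rational homology is exactly $g-1$.
\end{example}

\paragraph{Moduli space of curves.}
The group $\Mod_g(L)$ has the same rational cohomology as the moduli space $\M_g(L)$ of genus $g$ curves with full level $L$ structure. On these spaces the discrepancy is exponentially large.

\begin{corollary}[Unstable cohomology at even level]\label{corollary:level}
Let $g$ and $k$ be as in Theorem \ref{theorem:closed}, set $\eps_0 = (-1)^{g-(k-1)/2}$, and let $L$ be even. Then the $\Sp_{2g}(\Z/L)$-representation $\HH^k(\M_g(L);\Q)$ contains an irreducible representation of dimension $2^{g-1}(2^g+\eps_0)-1$.
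\end{corollary}

\paragraph{Motivation and history.}
The model for these questions is Borel's stability theorem \cite{Borel1,Borel2}. With the range found in \cite{LiSun,Tshishiku}, it says that the rational cohomology of $\Sp_{2g}(\Z)$ in degrees $k \leq g-1$ does not change on passing to a finite-index subgroup.

For $\Gamma$ containing $\Torelli_g$, Hain \cite{Hain} proved that \eqref{eqn:comparison} is an isomorphism for $k=1$ and $g \geq 3$. After the case $k=2$, Putman \cite{PutmanStable} proved his conjecture in all degrees, with the bound $g \geq 2k^2+7k+2$. In 2026, Gaifullin \cite{Gaifullin} showed that $\HH_k(\Torelli_g;\Q)$ is a finite-dimensional algebraic representation of $\Sp_{2g}(\Z)$ for $k \leq g-2$. By an argument sketched in \cite{PutmanH2}, this improves the bound to $g \geq k+2$. That leaves a gap of one degree between the ranges for $\Mod_g$ and for $\Sp_{2g}(\Z)$. It is natural to hope that the gap can be closed once $g \geq 3$. Theorem \ref{theorem:closed} shows that it cannot.

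In the negative direction, McCarthy \cite{McCarthy} showed that \eqref{eqn:comparison} can fail to be injective for $(g,k)=(2,1)$, and Fullarton--Putman \cite{FullartonPutman} showed this in the top degree $k=4g-5$. Level $2$ in genus $3$ has been studied by explicit geometry; see \cite{Bergvall}. We know of no earlier example in degree $g-1$ with $g \geq 3$.

\paragraph{Proof sketch.}
Write $k=2d-1$. Pandharipande--Pixton--Zvonkine \cite{PPZ3,PPZr} found relations in the cohomology of $\Mbar_g$ by computing a deformation of Witten's $r$-spin class with Teleman's theorem \cite{Teleman} and observing that it vanishes in high degrees. For $r=4$, the vanishing holds in every codimension $d > (g-1)/2$.

The square of a fourth root of the canonical bundle is a theta characteristic. We use this to lift these relations to the moduli space of spin curves of compact type. In the lifted relation, the coefficient of a boundary divisor depends on the parities of the spin structures on the two sides of the node. Subtracting the average of the relation over the spin structures of a given parity removes its interior term and leaves a relation among boundary classes alone. By the Gysin sequence, such a relation is the residue of a class in degree $2d-1$ on the moduli space of smooth spin curves. This class cannot come from $\M_g$ if its residue really depends on the parities. We check that it does by evaluating a Hodge integral in closed form.

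The power series in the relations are those of \cite{PPZr}. Our proof of the lifted relation adapts Teleman's method of attaching a curve of large genus.

\paragraph{Conjectures.}
We do not determine the optimal bound for even $k$, and we prove nothing new for $k=2$. Our results show that the first degree in which \eqref{eqn:comparison} fails to be injective for some $\Gamma$ containing $\Torelli_g$ is $g-1$ if $g$ is even, and is either $g-1$ or $g$ if $g \geq 3$ is odd. What remains is the following.

\begin{question}
Let $g \geq 3$ be odd. Is \eqref{eqn:comparison} an isomorphism for $k=g-1$ and all finite-index $\Gamma$ containing $\Torelli_g$?
\end{question}

\paragraph{Outline.}
In \S \ref{section:preliminaries} we state the general theorem and collect background. In \S \ref{section:reduction} we deduce Theorem \ref{theorem:main} and Corollary \ref{corollary:level} from it. The general theorem is proved in \S \ref{section:residue}, assuming two propositions. These are proved in \S \ref{section:relation} and \S \ref{section:nonvanishing}.

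\paragraph{Notation and conventions.}
From now on all homology and cohomology is rational. Moduli spaces are smooth Deligne--Mumford stacks over $\mathbb{C}$. We write $[x]_j$ for the component of a cohomology class $x$ in $\HH^{2j}$, and call $j$ its codimension. The letters $s$ and $t$ denote signs $\pm 1$, and $(-1)!!=1$.

\section{Preliminaries}\label{section:preliminaries}

\subsection{Surfaces with punctures and boundary components}

Let $\Mod_{g,b}^n$ be the group of mapping classes of a genus $g$ surface with $b$ boundary components and $n$ punctures that fix the punctures and the boundary pointwise. Capping off gives a surjection onto $\Mod_g$. Let $\Mod_{g,b}^n(\omega)$ be the preimage of $\Mod_g(\omega)$. It has finite index and contains the preimage of $\Torelli_g$. Theorem \ref{theorem:closed} is the case $b=n=0$ of the following.

\begin{theorem}[Unstable homology, general case]\label{theorem:general}
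Let $b,n \geq 0$, and let $g$ and $d$ be integers with $g \geq 2$ and $g/2 \leq d \leq g-1$. If $\Arf(\omega) \equiv g-d+1 \pmod 2$, then $\HH_{2d-1}(\Mod_{g,b}^n(\omega)) \rightarrow \HH_{2d-1}(\Mod_{g,b}^n)$ is not injective.
\end{theorem}

\subsection{Spin curves of compact type}

Let $\M_{g,n} \subset \M^c_{g,n} \subset \Mbar_{g,n}$ be the moduli spaces of smooth, compact type and stable $n$-pointed curves. Compact type means that every node separates. The groups $\HH_1(C;\Z/2)$ form a local system on $\M^c_{g,n}$. Let $\cS^c_{g,n}$ be the space of pairs $(C,q)$ with $C \in \M^c_{g,n}$ and $q$ a quadratic refinement of the intersection form on $\HH_1(C;\Z/2)$. This is an \'etale cover of $\M^c_{g,n}$ of degree $4^g$. Let $\cS_{g,n}$ be the part over $\M_{g,n}$. On a smooth curve, such forms correspond to spin structures and to theta characteristics \cite{Johnson}.

The \emph{parity} $\eps = (-1)^{\Arf(q)}$ is a locally constant function on $\cS^c_{g,n}$. For $g \geq 1$, each of its two values defines a connected component $\cS^{c,\pm}_{g,n}$, with smooth locus $\cS^{\pm}_{g,n}$. These have degrees $2^{g-1}(2^g \pm 1)$, so the average value of $\eps$ is $2^{-g}$. If $\omega$ has parity $\eps$, then $\HH^*(\cS^{\eps}_g) = \HH^*(\Mod_g(\omega))$.

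The forgetful maps and gluing maps of the $\M^c_{g,n}$ pull back to maps
$$\pi : \cS^c_{g,n+1} \rightarrow \cS^c_{g,n} \quad \text{and} \quad \xi : \cS^c_{g_1,n_1+1} \times \cS^c_{g_2,n_2+1} \rightarrow \cS^c_{g_1+g_2,n_1+n_2}.$$
The map $\pi$ is the universal curve. The map $\xi$ takes the orthogonal sum of the forms, so it multiplies parities. More generally, each stable tree $T$ has a gluing map $\xi_T$ from the product of the spaces $\cS^c_{g(x),n(x)}$ attached to its vertices $x$.

\subsection{Tautological classes and stable cohomology}

We use the classes $\psi_i$ and $\kappa_j = \pi_*(\psi_{n+1}^{j+1})$, pulled back to all covers. They satisfy the following identities for $j \geq 1$ and $i \leq n$ (see \cite{AC}):
\begin{equation}\label{eqn:tautological}
\begin{gathered}
\xi^*\kappa_j = \kappa_j \otimes 1 + 1 \otimes \kappa_j, \qquad \pi^*\kappa_j = \kappa_j - \psi_{n+1}^j,\\
\psi_{n+1}\psi_i^j = \psi_{n+1}\pi^*\psi_i^j, \qquad \pi_*\psi_{n+1} = 2g-2+n.
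\end{gathered}
\end{equation}
On the smooth locus, $\psi_i = \pi^*\psi_i$. The normal bundle of $\xi$ has first Chern class $-\psi-\psi'$, where $\psi$ and $\psi'$ belong to the two branches of the node.

\begin{theorem}[Madsen--Weiss, Looijenga, Putman]\label{theorem:stable}
For each $j$ there is a $G$ such that for all $g \geq G$ and $n \geq 0$, the rings $\HH^*(\M_{g,n})$ and $\HH^*(\cS^{\pm}_{g,n})$ agree in degrees at most $2j$ with the polynomial ring $\Q[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_n]$.
\end{theorem}

\noindent
For $\M_{g,n}$ this is \cite{MadsenWeiss} together with \cite[Proposition 2.2]{Looijenga}. For $\cS^{\pm}_{g,n}$ it then follows by transfer from the level $2$ case of \cite[Theorem A]{PutmanStable}.

\subsection{Averaging and the Gysin sequence}

For a finite \'etale cover $\nu$, set $\av = \nu_*/\deg \nu$. Then $\av \circ\, \nu^*$ is the identity, so $\nu^*$ is injective. If $i : Z \rightarrow X$ is a smooth closed substack of codimension $r$ in a smooth stack, there is an exact sequence
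$$\HH^{m-1}(X \setminus Z) \stackrel{\Res}{\longrightarrow} \HH^{m-2r}(Z) \stackrel{i_*}{\longrightarrow} \HH^m(X) \longrightarrow \HH^m(X \setminus Z).$$
It is compatible with averaging and with pullback along smooth maps. Since $i^*i_*$ is multiplication by the Euler class of the normal bundle, we get the following familiar fact (cf.\ \cite{AtiyahBott}).

\begin{lemma}\label{lemma:euler}
Suppose $x \in \HH^m(X)$ vanishes on $X \setminus Z$. Then $x|_Z$ is a multiple of the Euler class $e$ of the normal bundle. If in addition $x|_Z=0$ and multiplication by $e$ is injective on $\HH^{m-2r}(Z)$, then $x=0$.
\end{lemma}

\section{Reduction to the spin subgroups}\label{section:reduction}

We first record the known half of Theorem \ref{theorem:main}.

\begin{proposition}[Gaifullin, Borel]\label{proposition:range}
If $1 \leq k \leq g-2$ and $\Gamma < \Mod_g$ has finite index and contains $\Torelli_g$, then \eqref{eqn:comparison} is an isomorphism.
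\end{proposition}
\begin{proof}
The congruence subgroup property \cite{Mennicke} gives $\Mod_g(L) < \Gamma$ for some $L$. By transfer, it suffices to show that $\Sp_{2g}(\Z/L)$ acts trivially on $\HH^k(\Mod_g(L))$. Consider the Hochschild--Serre spectral sequence with $E_2^{p,q} = \HH^p(\Sp_{2g}(\Z,L);\HH^q(\Torelli_g))$, where $\Sp_{2g}(\Z,L)$ is the level $L$ subgroup. For $p+q=k$, the coefficient module is a finite-dimensional algebraic representation by \cite{Gaifullin}. Borel's theorem, in the range of \cite{LiSun,Tshishiku}, says that for such coefficients and $p<g$, restriction from $\Sp_{2g}(\Z)$ to a finite-index subgroup is an isomorphism on $\HH^p$. So the finite group $\Sp_{2g}(\Z/L)$ acts trivially on the graded pieces of a filtration of $\HH^k(\Mod_g(L))$, and hence on the whole space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main} assuming Theorem \ref{theorem:closed}]
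Proposition \ref{proposition:range} gives $3 \Rightarrow 1$, and $1 \Rightarrow 2$ is clear. If $(k+3)/2 \leq g \leq k+1$, then $g-1 \leq k \leq 2g-3$, so Theorem \ref{theorem:closed} shows that 2 fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:level} assuming Theorem \ref{theorem:closed}]
By transfer, $\HH^k(\Mod_g(L))$ contains a vector fixed by $\Mod_g(\omega)$ but not by $\Mod_g$. This vector defines an equivariant map to $\HH^k(\Mod_g(L))$ from the permutation representation on the $2^{g-1}(2^g+\eps_0)$ spin structures of parity $\eps_0$. The map is nonzero on the subspace of vectors with coefficient sum zero. That subspace is irreducible, because $\Sp_{2g}(\Z/2)$ acts doubly transitively on the quadratic forms of each parity \cite[\S 7.7]{DixonMortimer}.
\end{proof}

\section{The residue argument and the proof of the main theorem}\label{section:residue}

Set $c=-1/64$ and define
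$$P(z) = \sum_{m \geq 0} \frac{(4m-1)!!}{m!}(cz)^m, \qquad Q(z) = \sum_{m \geq 0} \frac{1+4m}{1-4m}\cdot\frac{(4m-1)!!}{m!}(cz)^m.$$
These are the series $B_{4,0}$ and $B_{4,2}$ of \cite{PPZr}. The formula given there for the inverse of the $R$-matrix says that $P(z)Q(-z)+P(-z)Q(z)=2$. It follows that for all signs $s$ and $t$,
\begin{equation}\label{eqn:edge}
E_{st}(z,w) = \frac{s+t-t\,P(sz)Q(tw)-s\,Q(sz)P(tw)}{z+w}
\end{equation}
is a power series. Note that $E_{st}(z,w)=E_{ts}(w,z)$ and $E_{s,-s}(z,0)=F(sz)$, where
\begin{equation}\label{eqn:F}
F(z) = \frac{P(z)-Q(z)}{z} = 8c\sum_{m \geq 0}\frac{(4m+1)!!}{m!}(cz)^m.
\end{equation}
Write $\log P(z) = \sum_{j \geq 1}\ell_j z^j$. On $\cS^c_{g,n}$, define
$$K_s = \exp\Big(-\sum_{j \geq 1}s^j\ell_j\kappa_j\Big), \qquad \theta_+ = \frac12, \qquad \theta_- = -\frac{(-1)^g\eps}{2}, \qquad \Theta_s = \theta_sK_s.$$
Finally, for $g \geq 2$ define a class on $\cS^c_g$ by
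\begin{equation}\label{eqn:graphsum}
\Phi_g = \sum_T \frac{1}{|\Aut T|}\sum_{\sigma}(\xi_T)_*\Big(\prod_{x}\Theta_{\sigma(x)}\prod_{\{x,y\}}E_{\sigma(x)\sigma(y)}(\psi,\psi')\Big).
\end{equation}
Here $T$ runs over the stable trees of genus $g$, and $\sigma$ runs over the ways of assigning a sign to each vertex. The first product is over the vertices, with $\Theta_{\sigma(x)}$ placed on the factor $\cS^c_{g(x),n(x)}$. The second is over the edges, with $\psi$ and $\psi'$ the cotangent classes on the sides of $x$ and $y$.

We need two facts, which are proved in \S \ref{section:relation} and \S \ref{section:nonvanishing} respectively.

\begin{proposition}[Relation theorem]\label{proposition:relation}
If $g \geq 2$ and $d>(g-1)/2$, then $[\Phi_g]_d=0$ in $\HH^{2d}(\cS^c_g)$.
\end{proposition}

\begin{proposition}[Nonvanishing theorem]\label{proposition:nonvanishing}
For every $d \geq 1$, the class $Y_d=[K_+F(\psi_1)]_{d-1}$ is nonzero in $\HH^{2d-2}(\M_{d,1})$.
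\end{proposition}

\begin{proof}[Proof of Theorem \ref{theorem:general}]
Set $\eps_0=(-1)^{g-d+1}$. Let $\Delta \subset \M^c_g$ be the locus of curves with exactly one node, whose two components have genera $d$ and $g-d$. Let $X=\M_g \cup \Delta$, an open substack of $\M^c_g$. Let $\nu:\widetilde{X} \rightarrow X$ be the restriction of the cover $\cS^{c,\eps_0}_g$, and let $i:\widetilde{\Delta} \rightarrow \widetilde{X}$ be the inclusion of the preimage of $\Delta$.

Only two trees contribute to the restriction of $[\Phi_g]_d$ to $\widetilde{X}$. The tree with no edges gives a polynomial in the $\kappa_j$, which has the form $\nu^*\beta$. The tree with one edge gives $i_*\rho$, where $\rho \in \HH^{2d-2}(\widetilde{\Delta})$ pulls back under the gluing map to
\begin{equation}\label{eqn:rho}
\Big[\sum_{s,t}(\Theta_s \otimes \Theta_t)\,E_{st}(\psi,\psi')\Big]_{d-1}.
\end{equation}
When $g=2d$, the gluing map is a double cover of $\widetilde{\Delta}$. In that case \eqref{eqn:rho} descends because it is symmetric, and the degree of the cover cancels the factor $1/|\Aut T|$.

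Since $d \geq g/2$, Proposition \ref{proposition:relation} gives $\nu^*\beta+i_*\rho=0$. Applying $\nu^*\av$ to this equation and subtracting, we find that $i_*(\rho-\nu^*\av\rho)=0$. The Gysin sequence therefore provides a class
$$\alpha \in \HH^{2d-1}(\cS^{\eps_0}_g) \quad \text{with} \quad \Res\alpha = \rho-\nu^*\av\rho.$$

Fix a smooth pointed curve $C'$ of genus $g-d$. Attaching $C'$ defines a map $\jmath:\M_{d,1} \rightarrow \Delta$. For each sign $\eps_1$, choose a quadratic form on $C'$ of parity $\eps_0\eps_1$. This is possible because $g-d \geq 1$. We obtain maps $\jmath_{\eps_1}:\cS^{\eps_1}_{d,1} \rightarrow \widetilde{\Delta}$, both lying over $\jmath$. By \eqref{eqn:rho}, the class $\jmath_{\eps_1}^*\rho$ is the pullback of
$$\rho_{\eps_1} = \sum_{s,t}\theta_s\theta'_t\,[K_sE_{st}(\psi_1,0)]_{d-1} \in \HH^{2d-2}(\M_{d,1}),$$
where
$$\theta_+=\theta'_+=\frac12, \qquad \theta_-=\frac{(-1)^{d-1}\eps_1}{2}, \qquad \theta'_-=-\frac{(-1)^{g-d}\eps_0\eps_1}{2}=\frac{\eps_1}{2}.$$
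The two terms with $s=t$ do not depend on $\eps_1$. For the other two, we have $[K_sF(s\psi_1)]_{d-1}=s^{d-1}Y_d$, so each equals $\eps_1Y_d/4$. Thus $\rho_+-\rho_-=Y_d$, which is nonzero by Proposition \ref{proposition:nonvanishing}.

Suppose that $\alpha$ were pulled back from $\M_g$. Then $\Res\alpha$, and hence $\rho$, would be pulled back from $\Delta$, say $\rho=\nu^*\rho_0$. Pullback to $\cS^{\pm}_{d,1}$ is injective, so we would get $\rho_+=\jmath^*\rho_0=\rho_-$, a contradiction. Therefore $\HH^{2d-1}(\Mod_g) \rightarrow \HH^{2d-1}(\Mod_g(\omega))$ is not surjective. Dualizing proves the case $b=n=0$.

For general $b$ and $n$, let $X'$ parametrize curves in $X$ with $b+n$ distinct ordered nonsingular points and nonzero tangent vectors at the first $b$ of them. The map $X' \rightarrow X$ is smooth, and the part of $X'$ over $\M_g$ is a classifying stack for $\Mod_{g,b}^n$. Pull $\alpha$ back to $X' \times_X \cS^{\eps_0}_g$. Its residue is the pullback of $\Res\alpha$. The maps $\jmath$ and $\jmath_{\pm}$ lift compatibly to $X'$ and its cover if we put all the points and tangent vectors in fixed positions on $C'$. So the argument of the previous paragraph shows that the pullback of $\alpha$ does not come from $\Mod_{g,b}^n$.
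\end{proof}

\begin{remark}
For $g=2$ and $d=1$, the relation on the even component reads $3\kappa_1=5\delta_{++}-3\delta_{--}$, where the subscripts are the parities of the two elliptic components. Since $\kappa_1=\frac75(\delta_{++}+\delta_{--})$ on compact type, it says that $\delta_{++}=9\delta_{--}$. This is the classical relation obtained by dividing the tenth power of one even theta constant by the product of all ten.
\end{remark}

\section{Proof of the relation theorem}\label{section:relation}

We identify $\Phi_g$ with a class that vanishes in high codimension by construction. Both classes belong to families compatible with gluing, a notion we define in \S \ref{section:theories}. The two families are built in \S \ref{section:graphsum} and \S \ref{section:witten}, and they are compared in \S \ref{section:compare}.

\subsection{Spin field theories}\label{section:theories}

Let $V$ be the commutative algebra with basis $\one,f$, where $\one$ is the unit and $f^2=\one$. It has idempotents $p_s=(\one+sf)/2$, and we write $v=v_+p_++v_-p_-$ for $v \in V$. Define
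$$\eta(v,w)=\frac{v_+w_+-v_-w_-}{2}.$$
Then $\eta(\one,f)=1$ and $\eta(\one,\one)=\eta(f,f)=0$. The bivector inverse to $\eta$ is
$$\one \otimes f+f \otimes \one=\sum_s 2s\,p_s \otimes p_s.$$
Bold letters $\mathbf{v}$ stand for lists of vectors of $V$.

\begin{definition}
A \emph{spin field theory} is a collection of $S_n$-equivariant multilinear maps $\Lambda_{g,n}:V^n \rightarrow \HH^{\mathrm{even}}(\cS^c_{g,n})$, for $2g-2+n>0$, such that $\Lambda_{0,3}(v,v',v'')=\eta(vv'v'',\one)$ and
\begin{equation}\label{eqn:gluing}
\xi^*\Lambda_{g_1+g_2,n_1+n_2}(\mathbf{v},\mathbf{v}')=\sum_s 2s\,\Lambda_{g_1,n_1+1}(\mathbf{v},p_s) \otimes \Lambda_{g_2,n_2+1}(\mathbf{v}',p_s).
\end{equation}
Its \emph{handle elements} $u_{\pm} \in V$ are defined by requiring that $[\Lambda_{1,1}(v)]_0=\eta(u_{\pm},v)$ on $\cS^{c,\pm}_{1,1}$.
\end{definition}

Let $n \geq 1$, and evaluate on a curve made of three-pointed rational components and $g$ elliptic tails of parities $\eps_1,\ldots,\eps_g$. By \eqref{eqn:gluing}, on the component of parity $\eps_1 \cdots \eps_g$ we have
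\begin{equation}\label{eqn:degreezero}
[\Lambda_{g,n}(v_1,\ldots,v_n)]_0=\eta(v_1 \cdots v_n\,u_{\eps_1} \cdots u_{\eps_g},\one).
\end{equation}
Since $\cS^{c,+}_{2,1}$ is connected, it follows that $u_+^2=u_-^2$.

\subsection{The graph sum}\label{section:graphsum}

Define $R_s(v;z)$, linear in $v \in V$, by
$$R_s(\one;z)=P(sz), \qquad R_s(f;z)=sQ(sz).$$
Thus $R_s(v;0)=v_s$. Define $\Phi_{g,n}(v_1,\ldots,v_n)$ by formula \eqref{eqn:graphsum}, now summing over stable trees with $n$ legs and inserting a factor $R_{\sigma(x)}(v_i;\psi_i)$ when leg $i$ is attached to the vertex $x$. In particular, $\Phi_{g,0}=\Phi_g$. The restriction to the smooth locus is
\begin{equation}\label{eqn:phismooth}
\Phi_{g,n}(\mathbf{v})|_{\cS_{g,n}}=\sum_s\theta_sK_s\prod_{i=1}^nR_s(v_i;\psi_i).
\end{equation}
This is the Givental formula of \cite[\S 2]{PPZ3}, except that the vertex weights involve the parity.

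\begin{lemma}\label{lemma:phi}
The classes $\Phi_{g,n}$ form a spin field theory with $u_+=f$ and $u_-=\one$. They also satisfy the following.
\begin{enumerate}
\item $\Phi_{g,n+1}(\mathbf{v},\one)=\pi^*\Phi_{g,n}(\mathbf{v})$ on $\cS_{g,n+1}$.
\item $\pi_*(\psi_1\Phi_{g,1}(\one))=(2g-2)\Phi_g$ on $\cS^c_g$ for $g \geq 2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The value of $\Phi_{0,3}$ and the handle elements can be read off from \eqref{eqn:phismooth}.

To prove \eqref{eqn:gluing}, use the formula for pulling back a boundary class along a gluing map \cite[Appendix A]{GraberPandharipande}. It holds on our spaces because they are \'etale over $\M^c_{g,n}$. It expresses $\xi^*\Phi_{g,n}$ as a sum over pairs of trees, joined along an edge $e$ that corresponds to the node of $\xi$. Let $s$ and $t$ be the signs at the ends of $e$. There are two contributions.
\begin{itemize}
\item If $e$ was already an edge of $T$, it acquires the Euler class of the normal bundle. This contributes $-(\psi+\psi')E_{st}(\psi,\psi')$.
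\item Otherwise $e$ arises by splitting a vertex of $T$, which forces $s=t$. From \eqref{eqn:tautological} and the definition of $\theta_s$ we get $\xi^*\Theta_s=2s\,\Theta_s \otimes \Theta_s$. This contributes $2s\delta_{st}=s+t$.
\end{itemize}
By \eqref{eqn:edge}, the two add up to $R_s(\one;\psi)R_t(f;\psi')+R_s(f;\psi)R_t(\one;\psi')$. This is the result of inserting the inverse of $\eta$ at two legs, so \eqref{eqn:gluing} holds.

By \eqref{eqn:tautological} we have $K_sP(s\psi_{n+1})=\pi^*K_s$. Together with \eqref{eqn:phismooth}, this gives conclusion 1.

For conclusion 2, multiplication by $\psi_1$ kills every tree whose leg lies on a trivalent vertex of genus $0$. Each remaining tree is a stable tree $T$ without legs, with a leg added at some vertex $x$. By the identity just noted and \eqref{eqn:tautological}, its term pushes forward to $2g(x)-2+n(x)$ times the term of $T$. These numbers sum over $x$ to $2g-2$.
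\end{proof}

\subsection{Witten's class}\label{section:witten}

Let $\mathbf{a}=(a_1,\ldots,a_n)$ with $a_i \in \{0,2\}$ and $\sum a_i \equiv 2g-2 \pmod 4$. The fourth roots $\cL$ of $\omega_C(-\sum a_ix_i)$ form an \'etale cover of $\M_{g,n}$ of degree $4^{2g}$, where $\omega_C$ is the canonical bundle and the $x_i$ are the marked points. Separating Dehn twists act trivially on the roots, so this extends to an \'etale cover $\cT_{g,\mathbf{a}}$ of $\M^c_{g,n}$. It has the same coarse space, and hence the same cohomology, as the compact type part of the moduli space of $4$-spin curves \cite{JKV}.

On a nodal curve, the degree congruence assigns weights $0$ and $2$, in some order, to the two branches of each node. A point of $\cT_{g,\mathbf{a}}$ then consists of a fourth root of the above kind on each irreducible component. Sending $\cL$ to the theta characteristic $\cL^2(\sum\frac{a_i}{2}x_i)$, one component at a time, gives an \'etale cover $\cT_{g,\mathbf{a}} \rightarrow \cS^c_{g,n}$ of degree $4^g$.

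Witten's class was constructed in \cite{PV}, and the axioms of \cite{JKV} were verified for it in \cite{PV,Polishchuk}. It restricts to a class $c_{g,\mathbf{a}}$ on $\cT_{g,\mathbf{a}}$ of codimension $(2g-2+\sum a_i)/4$ with the following properties.
\begin{itemize}
\item[(W1)] Its pullback under a gluing map is the product of the classes of the two sides.
\item[(W2)] If $a_n=0$, it is pulled back along the map forgetting the last point.
\item[(W3)] For $g=1$ and $\mathbf{a}=(0)$, it equals $1$ on the locus where $\cL$ has order $4$.
\end{itemize}
Property (W3) is a case of the convexity axiom, since such an $\cL$ has no cohomology.

Put $e_0=\one$ and $e_2=f$. Let $w_{g,n}(e_{a_1},\ldots,e_{a_n}) \in \HH^*(\cS^c_{g,n})$ be the average of $c_{g,\mathbf{a}}$, or $0$ if the congruence fails, and extend multilinearly. Define
\begin{equation}\label{eqn:shift}
\Omega_{g,n}(\mathbf{v})=\sum_{m \geq 0}\frac{4^m}{m!}(\pi_m)_*w_{g,n+m}(\mathbf{v},f,\ldots,f),
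\end{equation}
where $\pi_m$ forgets the last $m$ points. The $m$th term of $\Omega_{g,n}(e_{a_1},\ldots,e_{a_n})$ has codimension
\begin{equation}\label{eqn:codimension}
\frac{g-1}{2}+\frac{1}{4}\sum a_i-\frac{m}{2}.
\end{equation}
In particular, the sum is finite.

The $4$-spin cohomological field theory on $\Mbar_{g,n}$ is $4^g$ times the average of Witten's class over all the roots. So $4^g\av\Omega_{g,n}$ is the restriction to $\M^c_{g,n}$, and to insertions from $V$, of the shifted class $\mathsf{W}^{4,\tau}$ of \cite{PPZr} with $\tau=(0,0,4)$. We use the following computation from \cite[\S\S 2--3]{PPZr}, which rests on \cite{Teleman}.

\begin{theorem}[Pandharipande--Pixton--Zvonkine]\label{theorem:ppz}
On $\M_{g,n}$ we have
$$4^g\av\Omega_{g,n}(\mathbf{v})=2 \cdot 4^{g-1}K_+\prod_{i}R_+(v_i;\psi_i)+(-2)^{g-1}K_-\prod_iR_-(v_i;\psi_i).$$
\end{theorem}

\begin{remark}
Here is how to translate from \cite{PPZr}, where we take $r=4$ and $\phi=1$. On $V$, their trigonometric formula for the topological part of $\mathsf{W}^{4,\tau}$ becomes
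$$2 \cdot 4^{g-1}\prod(v_i)_++(-2)^{g-1}\prod(v_i)_-.$$
Their inverse $R$-matrix sends $e_a$ to $B^{\mathrm{even}}_{4,a}(z)e_a+B^{\mathrm{odd}}_{4,a}(z)e_{2-a}$, whose $p_s$-coordinate is $R_s(e_a;z)$. The translation by $z(\one-R^{-1}(z)\one)$ produces $K_s$ by the standard identity \cite{KMZ}
\begin{equation}\label{eqn:kappa}
K_s=\sum_{m \geq 0}\frac{1}{m!}(\pi_m)_*\prod_{i=n+1}^{n+m}\psi_i\big(1-P(s\psi_i)\big).
\end{equation}
\end{remark}

\begin{lemma}\label{lemma:omega}
The classes $\Omega_{g,n}$ form a spin field theory with $u_+=f$ and $u_-=\one$. They also satisfy the following.
\begin{enumerate}
\item $\Omega_{g,n+1}(\mathbf{v},\one)=\pi^*\Omega_{g,n}(\mathbf{v})$ on $\cS^c_{g,n+1}$.
\item $\av\Omega_{g,n}=\av\Phi_{g,n}$ on $\M_{g,n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Averaging (W1) and (W2) shows that the $w_{g,n}$ satisfy \eqref{eqn:gluing} and conclusion 1. These properties pass to $\Omega_{g,n}$ by the base change formulas
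$$\xi^*(\pi_m)_*=\sum_{I \sqcup J=\{1,\ldots,m\}}(\pi_I \times \pi_J)_*\xi_{I,J}^* \qquad \text{and} \qquad \pi^*(\pi_m)_*=(\pi_m)_*\pi^*.$$
Here $\xi_{I,J}$ is the gluing map with the extra points $I$ on the first side and $J$ on the second. These are the formulas used to shift an ordinary cohomological field theory \cite[\S 1.1]{PPZ3}, pulled back to \'etale covers.

Conclusion 2 follows from Theorem \ref{theorem:ppz} and \eqref{eqn:phismooth}, because $\av\eps=2^{-g}$. Its case $(g,n)=(0,3)$ gives the required value of $\Omega_{0,3}$.

It remains to find the handle elements. A torus has three even forms and one odd form, so the case $(g,n)=(1,1)$ of conclusion 2 gives $3u_++u_-=3f+\one$. By \eqref{eqn:codimension}, only the term $m=0$ contributes to $\Omega_{1,1}(\one)$. The roots lying over an even form have order $4$, so (W3) gives $\eta(u_+,\one)=1$. Hence $u_+=f+y\one$ and $u_-=(1-3y)\one$ for some $y \in \Q$. Comparing the coefficients of $f$ in $u_+^2=u_-^2$ shows that $y=0$.
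\end{proof}

\subsection{Comparison of the two theories}\label{section:compare}

We start with smooth curves of large genus.

\begin{lemma}\label{lemma:largegenus}
For each $j$ there is a $G$ such that $[\Omega_{g,n}]_j=[\Phi_{g,n}]_j$ on $\cS_{g,n}$ for all $g \geq G$ and all $n$.
\end{lemma}
\begin{proof}
Take $g$ in the range of Theorem \ref{theorem:stable}, and let $\Lambda$ be either $\Omega$ or $\Phi$. The restriction of $[\Lambda_{g,n}(\mathbf{v})]_j$ to $\cS^{\eps}_{g,n}$ is a unique polynomial $B^{\eps}_{g,n}(\mathbf{v})$ in the $\kappa$ and $\psi$ classes. We claim that for $v \in V$,
\begin{equation}\label{eqn:parities}
B^+_{g,n+1}(\mathbf{v},fv) \equiv B^-_{g,n+1}(\mathbf{v},v) \pmod{\psi_{n+1}}.
\end{equation}

Fix a smooth two-pointed genus $1$ curve with a form of parity $\eps$. Attaching it at the last marked point defines a map $\iota_{\eps}:\cS^{\eps}_{g,n+1} \rightarrow \cS^{c,+}_{g+1,n+1}$, under which its other point becomes the last marked point. The class
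$$[\Lambda_{g+1,n+1}(\mathbf{v},v)]_j-B^+_{g+1,n+1}(\mathbf{v},v)$$
vanishes on the smooth locus. Apply Lemma \ref{lemma:euler} to the union of the smooth locus and the open boundary divisor containing the image of $\iota_{\eps}$. It shows that the pullback of this class under $\iota_{\eps}$ is a multiple of $\psi_{n+1}$. By \eqref{eqn:gluing} and \eqref{eqn:degreezero}, the first term pulls back to $B^{\eps}_{g,n+1}(\mathbf{v},u_{\eps}v)$. The second term pulls back to the polynomial obtained from it by setting $\psi_{n+1}=0$, which does not depend on $\eps$. Since $u_+=f$ and $u_-=\one$, this proves \eqref{eqn:parities}.

Now let $A^{\eps}_{g,n}$ be the difference between the polynomials for $\Omega$ and for $\Phi$. By \eqref{eqn:parities},
$$A^-_{g,n+1}(\mathbf{v},p_s) \equiv sA^+_{g,n+1}(\mathbf{v},p_s) \pmod{\psi_{n+1}}.$$
By conclusion 2 of Lemma \ref{lemma:omega},
$$(1+2^{-g})A^+_{g,n+1}+(1-2^{-g})A^-_{g,n+1}=0.$$
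The number $(1+2^{-g})+s(1-2^{-g})$ is nonzero for both signs $s$. Hence $A^{\pm}_{g,n+1}(\mathbf{v},p_s) \equiv 0$, and summing over $s$ gives $A^{\pm}_{g,n+1}(\mathbf{v},\one) \equiv 0 \pmod{\psi_{n+1}}$. By conclusion 1 of Lemmas \ref{lemma:phi} and \ref{lemma:omega}, the left side is $\pi^*A^{\pm}_{g,n}(\mathbf{v})$. By \eqref{eqn:tautological}, this is congruent to $A^{\pm}_{g,n}(\mathbf{v})$ modulo $\psi_{n+1}$. So $A^{\pm}_{g,n}=0$.
\end{proof}

The next argument follows \cite{Teleman}.

\begin{lemma}\label{lemma:equal}
For $n \geq 1$ and $2g-2+n>0$, we have $\Omega_{g,n}=\Phi_{g,n}$ on $\cS^c_{g,n}$.
\end{lemma}
\begin{proof}
Write $\delta_{g,n}=\Omega_{g,n}-\Phi_{g,n}$ and induct on $g+n$. Suppose that $\delta_{g,n} \neq 0$, and let $j$ be the least codimension in which it takes a nonzero value. Choose $G \geq 1$ so that Theorem \ref{theorem:stable} and Lemma \ref{lemma:largegenus} apply in all codimensions at most $j$.

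Let $\cU \subset \cS^c_{g+G,n}$ be the open substack where the last marked point lies on an irreducible component of genus at least $G$. Call this the main component. Stratify $\cU$ by the genus and markings of the main component and of each connected component of the rest of the curve. Each stratum is smooth and has a finite \'etale cover of the form
\begin{equation}\label{eqn:stratum}
\cS_{G',m} \times \prod_{i=1}^r\cS^c_{g_i,n_i}, \qquad G' \geq G, \quad g_i \leq g, \quad 1 \leq n_i \leq n.
\end{equation}
The Euler class of its normal bundle pulls back to $\prod_{i=1}^r(-\psi_i-\psi'_i)$, where the $\psi_i$ belong to the nodes on the main component. By Theorem \ref{theorem:stable} and the K\"unneth formula, these $\psi_i$ behave as polynomial variables in degrees at most $2j$. The Euler class is monic in them up to sign, so multiplication by it is injective on $\HH^{2j-2r}$.

Order the strata by decreasing $2G'-2+m$, so that the union of any initial segment is open. The last stratum is the divisor $\cD=\cS_{G,2} \times \cS^c_{g,n}$. In every other stratum, all the pairs $(g_i,n_i)$ differ from $(g,n)$. On such a stratum, \eqref{eqn:gluing} expresses $\Omega$ and $\Phi$ in terms of their values on the factors of \eqref{eqn:stratum}. On the first factor these agree in codimensions at most $j$ by Lemma \ref{lemma:largegenus}, and on the other factors they agree by induction. So $[\delta_{g+G,n}(\mathbf{v})]_j$ vanishes on every stratum except possibly $\cD$. Applying Lemma \ref{lemma:euler} one stratum at a time, we see that it vanishes on $\cU \setminus \cD$. Hence its restriction to $\cD$ is a multiple of $\psi+\psi'$, where $\psi$ comes from $\cS_{G,2}$.

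On the other hand, consider the part $\cS^+_{G,2} \times \cS^c_{g,n}$ of $\cD$. By \eqref{eqn:gluing}, \eqref{eqn:degreezero}, Lemma \ref{lemma:largegenus} and the minimality of $j$, the restriction to it is
$$1 \otimes [\delta_{g,n}(v_1,\ldots,v_{n-1},f^Gv_n)]_j.$$
A nonzero multiple of $\psi+\psi'$ has positive degree in the variable $\psi$, so this class is zero. Since $f$ is invertible, we get $[\delta_{g,n}]_j=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:relation}]
By Lemmas \ref{lemma:phi}, \ref{lemma:equal} and \ref{lemma:omega},
$$(2g-2)\Phi_g=\pi_*(\psi_1\Phi_{g,1}(\one))=\pi_*(\psi_1\Omega_{g,1}(\one))=\pi_*(\psi_1\pi^*\Omega_{g,0})=(2g-2)\Omega_{g,0}.$$
By \eqref{eqn:codimension}, the class $\Omega_{g,0}$ vanishes in every codimension greater than $(g-1)/2$.
\end{proof}

\section{Proof of the nonvanishing theorem}\label{section:nonvanishing}

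We will pair $Y_d$ with the product $\lambda_d\lambda_{d-1}$ of Chern classes of the Hodge bundle. The following formula was conjectured by Faber \cite{Faber}; see \cite{BuryakShadrin} for a proof and for references to earlier ones.

\begin{theorem}[Faber's formula]\label{theorem:faber}
For $d \geq 2$ there is a constant $C_d \neq 0$ such that whenever $k_i \geq 1$ and $\sum_{i=1}^n k_i=d+n-2$,
$$\int_{\Mbar_{d,n}}\lambda_d\lambda_{d-1}\psi_1^{k_1} \cdots \psi_n^{k_n}=C_d\,\frac{(2d+n-3)!}{\prod_i(2k_i-1)!!}.$$
\end{theorem}

The formula also holds when $k_1=0$ and all the other $k_i$ are at least $2$. This follows from the string equation, because in that case $\sum_{i \geq 2}(2k_i-1)=2d+n-3$.

Define
$$\widehat{P}(x)=\sum_{m \geq 0}\frac{(4m-1)!!}{m!\,(2m+1)!!}x^m, \qquad \widehat{F}(x)=\sum_{m \geq 0}\frac{(4m+1)!!}{m!\,(2m-1)!!}x^m.$$

\begin{lemma}\label{lemma:coefficient}
For $d \geq 1$, the coefficient of $x^{d-1}$ in $\widehat{F}/\widehat{P}^{2d-1}$ is $4^{d-1}(2d-1)$.
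\end{lemma}
\begin{proof}
Put $x=2y^2$. Then
\begin{align*}
\widehat{P}&=\sum_{m \geq 0}\frac{1}{2m+1}\binom{4m}{2m}y^{2m}=\frac{\sqrt{1+4y}-\sqrt{1-4y}}{4y},\\
\widehat{F}&=\sum_{m \geq 0}(4m+1)\binom{4m}{2m}y^{2m}=\frac{(1+4y)^{-3/2}+(1-4y)^{-3/2}}{2}.
\end{align*}
Next put $4y=\sin 2\vartheta$ and $w=\sin\vartheta$, so that $\sqrt{1 \pm 4y}=\cos\vartheta \pm \sin\vartheta$. We find
$$y\widehat{P}=\frac{w}{2}, \qquad \widehat{F}=\frac{(1+2w^2)\cos\vartheta}{(1-2w^2)^3}, \qquad dy=\frac{1-2w^2}{2\cos\vartheta}\,dw.$$
The coefficient of $y^{2d-2}$ in $\widehat{F}/\widehat{P}^{2d-1}$ is therefore
$$\Res_{y=0}\frac{\widehat{F}\,dy}{(y\widehat{P})^{2d-1}}=4^{d-1}\Res_{w=0}\frac{1+2w^2}{(1-2w^2)^2}\,\frac{dw}{w^{2d-1}}=4^{d-1} \cdot 2^{d-1}(2d-1).$$
Dividing by $2^{d-1}$ gives the coefficient of $x^{d-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:nonvanishing}]
We have $Y_1=8c \neq 0$, so assume that $d \geq 2$. The polynomial defining $Y_d$ also defines a class $\overline{Y}_d$ on $\Mbar_{d,1}$. If $Y_d=0$, then $\overline{Y}_d$ is a sum of classes pushed forward along the gluing maps of the boundary divisors \cite[Corollaire 8.2.8]{Deligne}. Each of these divisors lies over the boundary of $\Mbar_d$, so $\lambda_d\lambda_{d-1}$ pulls back to zero under each of these maps \cite{Faber}. It therefore suffices to show that $\int\lambda_d\lambda_{d-1}\overline{Y}_d \neq 0$.

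The identity \eqref{eqn:kappa} holds on $\Mbar_{d,1}$. Together with \eqref{eqn:tautological}, it gives
$$\int_{\Mbar_{d,1}}\lambda_d\lambda_{d-1}\overline{Y}_d=\sum_{m \geq 0}\frac{1}{m!}\int_{\Mbar_{d,1+m}}\lambda_d\lambda_{d-1}F(\psi_1)\prod_{i=2}^{m+1}\psi_i\big(1-P(\psi_i)\big).$$
In each monomial, the exponents of $\psi_2,\ldots,\psi_{m+1}$ are at least $2$. Write $\langle x^{d-1}\rangle$ for the operation of taking the coefficient of $x^{d-1}$. By \eqref{eqn:F}, Theorem \ref{theorem:faber} and its extension to $k_1=0$, the sum equals
$$8c^dC_d\sum_{m \geq 0}\frac{(2d+m-2)!}{m!}\,\langle x^{d-1}\rangle\,\widehat{F}\,(1-\widehat{P})^m=8c^dC_d\,(2d-2)!\,\langle x^{d-1}\rangle\,\frac{\widehat{F}}{\widehat{P}^{2d-1}}.$$
By Lemma \ref{lemma:coefficient}, this is $8c^dC_d\,4^{d-1}(2d-1)!$, which is not zero.
\end{proof}

\end{document}
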